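\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{rem*}{Remark}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\Zh}{\mathbb{Z}[1/2]}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\eps}{\varepsilon}
\def\w{\widetilde}

\numberwithin{equation}{section}
\usepackage[colorlinks,linktocpage]{hyperref}

\begin{document}
\title[Van Kampen obstructions and the algebraic $g$-conjecture]{Van Kampen obstructions and counterexamples to the algebraic $g$-conjecture}
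\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 05E45, 13F55; Secondary 13E10, 57P05, 57Q35.}

\begin{abstract}
We disprove the algebraic $g$-conjecture for rational homology spheres. In dimensions $6$, $8$, $10$ and in every dimension at least $12$, we construct a $\Zh$-homology sphere that does not have the weak Lefschetz property over any field of characteristic different from $2$. The main step is to show that, for $m\geqslant3$, every $m$-dimensional simplicial complex is a subcomplex of a $2m$-dimensional $\Zh$-homology sphere. In each odd characteristic we also construct PL spheres without the weak Lefschetz property. In the positive direction, a rational homology sphere has the Lefschetz property over $\Qq$ as soon as its vertex links are $\Ff_2$-homology spheres.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\renewcommand{\thethm}{\arabic{thm}}

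This paper concerns the general form of a conjecture that goes back to McMullen \cite{Mc71}; its history is surveyed in \cite{Sw14}.

\begin{conj}[$g$-conjecture]\label{conj:g}
If $\Delta$ is a rational homology sphere, then its $g$-vector is an $M$-vector.
\end{conj}

Here a homology sphere is a simplicial complex all of whose links, including the link of the empty face, have the homology of spheres of the appropriate dimensions. Suppose that $\Delta$ is a homology $(d-1)$-sphere over an infinite field $\kk$. Let $A=\kk[\Delta]/\Theta$ be the quotient of its face ring by a linear system of parameters (l.s.o.p.), graded so that the variables have degree one. The numbers $h_i=\dim A_i$ depend only on the face numbers of $\Delta$, and the \emph{$g$-vector} has entries $g_i=h_i-h_{i-1}$ for $0\leqslant i\leqslant d/2$. An \emph{$M$-vector} is the Hilbert function of a graded algebra generated in degree one.

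One says that $\Delta$ has the \emph{Lefschetz property} over $\kk$ if, for some $\Theta$ and some linear form $\ell$, the maps
\[\cdot\,\ell^{d-2i}:A_i\to A_{d-i},\qquad i\leqslant d/2,\]
are bijective. It has the \emph{weak Lefschetz property} (WLP) if, for some $\Theta$ and $\ell$, every map $\cdot\,\ell:A_i\to A_{i+1}$ is injective or surjective. Either property implies that the $g$-vector is the Hilbert function of $A/(\ell)$. Stanley \cite{S80} proved the Lefschetz property for boundaries of simplicial polytopes, and the standard approach to Conjecture \ref{conj:g} has been through the following statement.

\begin{conj}[algebraic $g$-conjecture]\label{conj:alg}
All rational homology spheres have the Lefschetz property over $\Qq$.
\end{conj}

Fan \cite{Fan20} showed that every rational homology sphere satisfies Conjecture \ref{conj:g} after stellar subdivisions at suitable faces of middle dimension. In odd dimensions the subdivided sphere has the WLP. Later, Papadakis and Petrotou \cite{PP20} proved the Lefschetz property in characteristic $2$ by an anisotropy argument, and Karu and Xiao \cite{KX23} lifted the anisotropy theorem to $\Qq$. This settles both conjectures for $\Ff_2$-homology spheres. In characteristic $p$, Karu, Larson and Stapledon \cite{KLS24} proved that a generic linear form is injective on $A_i$ for $i\leqslant(d-1)/p$. A proof of Conjecture \ref{conj:alg} was announced by Adiprasito \cite{A18}, and the Lefschetz property for all cycles over all infinite fields was announced by Adiprasito, Papadakis and Petrotou \cite[Theorem I]{APP21}.

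We show that Conjecture \ref{conj:alg} is false, even in its weak form.

\begin{thm}\label{thm:main}
Let $n\in\{6,8,10\}$ or $n\geqslant12$. There is an $n$-dimensional $\Zh$-homology sphere that has neither the WLP nor the Lefschetz property over any infinite field of characteristic different from $2$.
\end{thm}

In particular, the subdivisions in Fan's weak Lefschetz theorem cannot be omitted, nor confined to faces of higher dimension (Corollary \ref{cor:subdivision}).

Kalai and Sarkaria observed that the Lefschetz property limits the number of $m$-faces of a subcomplex of a $2m$-sphere; see \cite{Ka02,A18}. We deduce Theorem \ref{thm:main} from the fact that, once $2$ is inverted, there is no restriction at all on such subcomplexes.

\begin{thm}\label{thm:universal}
Let $m\geqslant3$. Every finite simplicial complex of dimension $m$ is a subcomplex of a $2m$-dimensional $\Zh$-homology sphere $\Delta$. Moreover, $\Delta$ can be chosen so that the link of every face with at least two vertices is an integral homology sphere.
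\end{thm}

The reason is that the van Kampen obstruction has order at most two. In \S\ref{sec:universal} we remove it by introducing singular vertices whose links have $2$-torsion in their homology. The same obstruction does not detect odd torsion, and this gives counterexamples among genuine spheres in odd characteristic.

\begin{thm}\label{thm:PL}
Let $p$ be an odd prime, and let $n=6$ or $n\geqslant8$. There is a PL $n$-sphere that does not have the Lefschetz property over any infinite field of characteristic $p$. If $n$ is even, it does not have the WLP over any such field.
\end{thm}

Together with \cite{PP20,KX23}, this shows that all PL spheres have the Lefschetz property over an infinite field $\kk$ if and only if $\operatorname{char}\kk$ is $0$ or $2$. The examples also show that generic anisotropy fails for PL spheres in odd characteristic and for rational homology spheres in characteristic zero (Corollary \ref{cor:isotropic}). These cases were left open in \cite{APP21} and \cite{KX23}, respectively.

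Theorems \ref{thm:main} and \ref{thm:PL} contradict the announcements in \cite{A18} and \cite[Theorem I]{APP21} in the generality stated there. They do not conflict with the characteristic $2$ results of \cite{APP21}, or with \cite{PP20,KX23,KLS24}.

Finally, singular vertices are necessary for a counterexample over $\Qq$.

\begin{thm}\label{thm:positive}
Let $\Delta$ be a rational homology $(d-1)$-sphere with $d\geqslant3$.
\begin{enumerate}[(a)]
\item If all vertex links are $\Ff_2$-homology spheres, then $\Delta$ has the Lefschetz property over $\Qq$.
\item Put $r=2$ if $d$ is even and $r=3$ if $d$ is odd. If the links of all faces with $r$ vertices are $\Ff_2$-homology spheres, then $\Delta$ satisfies Conjecture \ref{conj:g}.
\end{enumerate}
\end{thm}

Part (a) covers every triangulated closed manifold with the rational homology of a sphere. The even-dimensional examples in Theorem \ref{thm:main} show that vertex links cannot be replaced by edge links in (a).

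\begin{rem*}
We neither prove nor disprove the numerical Conjecture \ref{conj:g} for arbitrary rational homology spheres. Our even-dimensional examples satisfy it, by Theorem \ref{thm:positive}(b). Conjecture \ref{conj:alg} holds in dimensions at most $3$ by Theorem \ref{thm:positive}(a), and we leave it undecided in dimensions $4$, $5$, $7$, $9$ and $11$.
\end{rem*}

Theorems \ref{thm:universal}, \ref{thm:main}, \ref{thm:PL} and \ref{thm:positive} are proved in \S\ref{sec:universal}, \S\ref{sec:WLP}, \S\ref{sec:PL} and \S\ref{sec:anisotropy}, respectively. Two lemmas on triangulations are deferred to Appendix \ref{appdx}.

\section{Preliminaries}
\renewcommand{\thethm}{\thesection.\arabic{thm}}

\subsection{Notation and conventions}
All simplicial complexes are finite. We write $\lk_\rho\Delta$ and $\st_\rho\Delta$ for the link and the star of a face $\rho$, and $\Delta-v$ for the subcomplex of faces that do not contain the vertex $v$. The group of integral $m$-chains is $C_m(\Delta)$.

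For a commutative ring $R$, an $n$-dimensional complex $\Delta$ is an \emph{$R$-homology manifold} if $H_*(|\Delta|,|\Delta|-y;R)\cong\w H_*(S^n;R)$ for every point $y$. It is an \emph{$R$-homology sphere} if in addition $H_*(\Delta;R)\cong H_*(S^n;R)$. This agrees with the description by links given in the introduction. Joins of $R$-homology spheres are $R$-homology spheres. By the universal coefficient theorem, a $\Zh$-homology sphere is a $\kk$-homology sphere for every field $\kk$ of characteristic different from $2$.

\subsection{Face rings and l.s.o.p.}
Let $\kk$ be an infinite field and $\dim\Delta=d-1$. The face ring $\kk[\Delta]$ is the polynomial ring on variables $x_v$, one for each vertex, modulo the monomials $\xx_\rho=\prod_{v\in\rho}x_v$ with $\rho\notin\Delta$. An l.s.o.p.\ is a sequence $\Theta$ of $d$ linear forms such that $A=\kk[\Delta]/\Theta$ is finite-dimensional. These sequences form a nonempty Zariski open set, and $A$ is spanned by the face monomials $\xx_\rho$.

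If $\Delta$ is a $\kk$-homology sphere, then $A$ is a Poincar\'e duality algebra with top degree $d$, and $A_d$ is spanned by the monomial of any facet. We refer to \cite{S96} for these facts. The following consequence is well known.

\begin{lem}\label{lem:middle}
Let $\Delta$ be a $\kk$-homology $(d-1)$-sphere and $j=\lfloor d/2\rfloor$. If $\Delta$ has the WLP or the Lefschetz property with respect to $(\Theta,\ell)$, then $\cdot\,\ell:A_j\to A_{j+1}$ is surjective.
\end{lem}
\begin{proof}
This is immediate for the Lefschetz property. Assume the WLP. If $d$ is odd, then $\dim A_j=\dim A_{j+1}$ and we are done. If $d$ is even and the map is not surjective, it is injective. Its dual $A_{j-1}\to A_j$ is then surjective. Thus $A/(\ell)$ vanishes in degree $j$, and hence in degree $j+1$, a contradiction.
\end{proof}

\subsection{Algebraic results on spheres and manifolds}
We use two theorems from the literature.

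\begin{thm}[Novik--Swartz \cite{NS09}]\label{thm:NS}
Let $M$ be a connected orientable $\kk$-homology $(d-1)$-manifold without boundary, and let $A=\kk[M]/\Theta$ for an l.s.o.p.\ $\Theta$. For $1\leqslant i\leqslant d-1$, the socle of $A$ has dimension $\binom di\dim\w H_{i-1}(M;\kk)$ in degree $i$. If $I$ is the sum of these components of the socle, then $A/I$ is a Poincar\'e duality algebra with top degree $d$.
\end{thm}

\begin{thm}[Karu--Xiao {\cite[Theorem 1.3]{KX23}}]\label{thm:KX}
Let $\Sigma$ be an $\Ff_2$-homology $(e-1)$-sphere. Let $\theta_k=\sum_va_{kv}x_v$, $1\leqslant k\leqslant e$, where the $a_{kv}$ are indeterminates, and put $A=\Qq(a_{kv})[\Sigma]/(\theta_1,\dots,\theta_e)$. Then $(\sum_vx_v)^{e-2i}u^2\neq0$ for every nonzero $u\in A_i$ with $i\leqslant e/2$.
\end{thm}

\subsection{Embeddings of simplicial complexes}\label{subsec:vk}
Let $K$ be an $m$-dimensional complex with its faces oriented, and put $\eps=(-1)^m$. Let $f$ be a general position PL map from $K$ to an oriented PL $2m$-manifold. For disjoint $m$-faces $\sigma,\tau$, let $\nu_f(\sigma,\tau)$ be the algebraic intersection number of $f(\sigma)$ and $f(\tau)$. Then $\nu_f(\tau,\sigma)=\eps\nu_f(\sigma,\tau)$.

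We call an integer function $\nu$ on pairs of disjoint $m$-faces \emph{trivial} if
\begin{equation}\label{eq:trivial}
\nu(\sigma,\tau)=\lambda(\sigma,\partial\tau)+\eps\lambda(\tau,\partial\sigma)
\end{equation}
on all such pairs, for some bilinear map $\lambda:C_m(K)\times C_{m-1}(K)\to\Zz$ that vanishes on pairs of intersecting faces. The trivial functions are exactly the changes of $\nu_f$ produced by finger moves of $m$-faces around $(m-1)$-faces.

For maps to $\Rr^{2m}$, the class of $\nu_f$ modulo trivial functions does not depend on $f$. It is the \emph{van Kampen obstruction}; see \cite{FKT94,Me09}. Composing $f$ with a reflection changes the sign of $\nu_f$. Hence
\begin{equation}\label{eq:order2}
2\nu_f\text{ is trivial for every general position map }f:K\to\Rr^{2m}.
\end{equation}

The next theorem is due to van Kampen, Shapiro and Wu for Euclidean space, and to Harris and Johnson for manifolds.

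\begin{thm}[{\cite{Ha69}, \cite[Corollary 2 and Theorem 4]{Jo02}}]\label{thm:vk}
Let $m\geqslant3$, let $K$ be a connected $m$-dimensional complex, and let $M$ be a closed, oriented, simply connected smooth $2m$-manifold with its PL structure. If $f:K\to M$ is a general position PL map and $\nu_f$ is trivial, then $f$ is homotopic to a PL embedding.
\end{thm}

The proof makes $\nu_f$ zero by finger moves, separates disjoint faces by Whitney moves, and removes the remaining double points by van Kampen's moves. Each of these moves is a homotopy. For the PL version see also \cite[\S5]{PT19} and \cite[\S2]{Sk21}.

The \emph{deleted product} $\w K$ is the union of the cells $\sigma\times\tau$ over all pairs of disjoint faces of $K$, with the involution that exchanges the factors. It is an equivariant deformation retract of the complement of the diagonal in $|K|\times|K|$ \cite{Hu60}.

\begin{thm}[Weber \cite{We67}]\label{thm:weber}
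Suppose that $2n\geqslant3(\dim K+1)$ and that there is an equivariant map from $\w K$ to $S^{n-1}$ with the antipodal action. Then $K$ has a PL embedding in $\Rr^n$.
\end{thm}

\begin{thm}[Adiprasito--Pat\'akov\'a \cite{AP24}]\label{thm:fary}
If $K$ has a PL embedding in a PL manifold, then some PL triangulation of that manifold contains $K$ as a subcomplex.
\end{thm}

\section{Subcomplexes of rational homology spheres}\label{sec:universal}

In this section we prove Theorem \ref{thm:universal}. Fix $m\geqslant3$ and an $m$-dimensional complex $\Gamma$. After enlarging $\Gamma$, we may assume that it is connected. Put $\eps=(-1)^m$ and $C=C_m(\Gamma)$.

We will embed $\Gamma$ in a connected sum $M$ of copies of $S^m\times S^m$, together with a bouquet of $m$-spheres at each vertex. The spheres will form a basis of $H_m(M;\Zh)$, and collapsing the bouquets will give the required homology sphere.

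\subsection{Local cochains}
\begin{Def}
A cochain $\beta:C\to\Zz$ is \emph{local at the vertex $v$} if its restriction to $\Gamma-v$ is a coboundary.
\end{Def}

A coboundary is local at every vertex. The indicator cochain $\mathbf 1_\sigma$ of an $m$-face $\sigma$ is local at every vertex of $\sigma$.

For $E=\Zz^r$ and $E^\vee=\mathrm{Hom}(E,\Zz)$, let $H=E\oplus E^\vee$ carry the form
\[(e,\xi)\cdot(e',\xi')=\xi'(e)+\eps\,\xi(e').\]
This is the intersection form of the connected sum of $r$ copies of $S^m\times S^m$.

\begin{lem}\label{lem:lattice}
Let $\nu$ be an integer function on pairs of disjoint $m$-faces of $\Gamma$ such that $2\nu$ is trivial. Then there are an integer $r\geqslant1$, vertices $v_1,\dots,v_r$ (not necessarily distinct), elements $s_1,t_1,\dots,s_r,t_r\in H$ and a homomorphism $\psi:C\to H$ with the following properties.
\begin{enumerate}[(a)]
\item $\psi(\sigma)\cdot\psi(\tau)=-\nu(\sigma,\tau)$ for all disjoint $m$-faces $\sigma,\tau$.
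\item $s_i\cdot s_j=t_i\cdot t_j=0$ and $s_i\cdot t_j=2\delta_{ij}$ for all $i,j$.
\item The cochains $c\mapsto s_i\cdot\psi(c)$ and $c\mapsto t_i\cdot\psi(c)$ are local at $v_i$.
\end{enumerate}
\end{lem}
\begin{proof}
For a bilinear form $X$ on a lattice, put $X^*(x,y)=\eps X(y,x)$, and call $X$ \emph{skew} if $X+X^*=0$. Extend $\nu$ by zero on intersecting pairs, and regard it as a bilinear form on $C$. It has zero diagonal and satisfies $\nu^*=\nu$. Order the $m$-faces and let $B$ be the upper triangular part of $\nu$, so that $\nu=B+B^*$.

Choose $\lambda$ as in \eqref{eq:trivial} for $2\nu$. Define $P(\sigma,\tau)=\lambda(\sigma,\partial\tau)$ if $\sigma\cap\tau=\varnothing$, and $P(\sigma,\tau)=0$ otherwise. Then $P+P^*=2\nu$, so $S=P-2B$ is skew. We can write
\begin{equation}\label{eq:P}
P=\sum_\sigma\mathbf 1_\sigma\otimes\lambda(\sigma,\partial(\,\cdot\,))\;-\sum_{\sigma\cap\tau\neq\varnothing}\mathbf 1_\sigma\otimes\lambda(\sigma,\partial\tau)\mathbf 1_\tau.
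\end{equation}
List all the terms on the right as $\alpha_i\otimes\beta_i$, $1\leqslant i\leqslant r$, with $\alpha_i=\mathbf 1_\sigma$ and the sign absorbed in $\beta_i$. We keep the terms with $\beta_i=0$. For a term of the first sum, let $v_i$ be a vertex of $\sigma$. For a term of the second sum, let $v_i$ be a vertex of $\sigma\cap\tau$. In both cases $\alpha_i$ and $\beta_i$ are local at $v_i$.

Let $e_1,\dots,e_r$ be the standard basis of $E=\Zz^r$, with dual basis $e_i^\vee$. Define $\alpha:C\to E$ by $\alpha c=\sum_i\alpha_i(c)e_i$. Every $\mathbf 1_\sigma$ occurs among the $\alpha_i$, so there is a homomorphism $\pi:E\to C$ with $\pi\alpha=\mathrm{id}$. Define a bilinear map $Q:E\times C\to\Zz$ by
\[Q(e_i,c)=\beta_i(c)-2B(\pi e_i,c).\]
By \eqref{eq:P}, $Q(\alpha c',c)=S(c',c)$. Now define a form on $E$ by
\[D(e,e')=Q(e,\pi e')-\eps\,Q(e',\pi e)-S(\pi e,\pi e').\]
It is skew, and
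\begin{equation}\label{eq:D}
D(e,\alpha c)=Q(e,c)-\eps S(c,\pi e)-S(\pi e,c)=Q(e,c).
\end{equation}

Put
\[\psi(c)=\big(\alpha c,\,-B(\pi(\,\cdot\,),c)\big),\qquad s_i=\big(2e_i,\,D(\,\cdot\,,e_i)\big),\qquad t_i=(0,e_i^\vee).\]
Then $\psi(c)\cdot\psi(c')=-B(c,c')-\eps B(c',c)=-\nu(c,c')$, which is (a). Next, $s_i\cdot s_j=2(D+D^*)(e_i,e_j)=0$, and the other identities in (b) are immediate. Finally, $t_i\cdot\psi(c)=\eps\alpha_i(c)$, and by \eqref{eq:D},
\begin{align*}
s_i\cdot\psi(c)&=-2B(\pi e_i,c)+\eps D(\alpha c,e_i)\\
&=-2B(\pi e_i,c)-Q(e_i,c)=-\beta_i(c).
\end{align*}
This proves (c).
\end{proof}

\subsection{An embedding in a manifold}
Choose a general position PL map $f_0:\Gamma\to\Rr^{2m}$. By \eqref{eq:order2}, Lemma \ref{lem:lattice} applies to $\nu=\nu_{f_0}$. Let $M$ be the connected sum of $r$ copies of $S^m\times S^m$, and identify $H_m(M;\Zz)$ with $H$.

Form a complex $\Gamma^+$ by attaching to $\Gamma$, at the vertex $v_i$, two copies $S_i$ and $T_i$ of the boundary of an $(m+1)$-simplex, for each $i$. All other vertices of these spheres are new and distinct.

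\begin{prop}\label{prop:embedding}
There is a PL embedding $\Gamma^+\to M$ under which $S_i$ and $T_i$, suitably oriented, represent $s_i$ and $t_i$.
\end{prop}
\begin{proof}
Regard $f_0$ as a map into the interior of a ball in $M$. Since $f_0(\Gamma)$ is a nowhere dense polyhedron, we can extend $f_0$ over $\Gamma^+$ so that $S_i$ and $T_i$ bound small simplices which meet $f_0(\Gamma)$ and one another only at the attaching vertices. Then $\nu_{f_0}$ vanishes on every disjoint pair that involves a new face.

Choose facets $\sigma_i\in S_i$ and $\tau_i\in T_i$ containing $v_i$. Extend $\psi$ by $\psi(\sigma_i)=s_i$, $\psi(\tau_i)=t_i$, and by zero on the other new $m$-faces.

We now use the tubing construction of Pat\'ak and Tancer \cite{PT19}. The manifold $M$ is $(m-1)$-connected. So for each $m$-face $\sigma$, the class $\psi(\sigma)$ is represented by a general position map of $S^m$ into the complement of the ball. Join this sphere to $f_0(\sigma)$ by a thin tube along an arc that misses all the other faces and spheres. We obtain a map $f:\Gamma^+\to M$ with $f_*[S_i]=s_i$, $f_*[T_i]=t_i$ and
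\[\nu_f(\sigma,\tau)=\nu_{f_0}(\sigma,\tau)+\psi(\sigma)\cdot\psi(\tau).\]

We claim that $\nu_f$ is trivial. It vanishes on disjoint pairs in $\Gamma$ by Lemma \ref{lem:lattice}(a). It vanishes on disjoint pairs of new faces by Lemma \ref{lem:lattice}(b), because $\sigma_i$ and $\tau_i$ are not disjoint. Up to order, the only pairs on which it can be nonzero are $(\sigma_i,\tau)$ and $(\tau_i,\tau)$ with $\tau\in\Gamma-v_i$. By Lemma \ref{lem:lattice}(c), there are $(m-1)$-cochains $\gamma_i,\gamma_i'$ on $\Gamma-v_i$ such that
\[\nu_f(\sigma_i,\tau)=\gamma_i(\partial\tau),\qquad\nu_f(\tau_i,\tau)=\gamma'_i(\partial\tau)\]
for all such $\tau$. Put $\lambda(\sigma_i,\rho)=\gamma_i(\rho)$ and $\lambda(\tau_i,\rho)=\gamma'_i(\rho)$ for $\rho\in\Gamma-v_i$, and $\lambda=0$ on all other pairs. No $(m-1)$-face of a new sphere lies in $\Gamma$, so \eqref{eq:trivial} holds for $\nu_f$. This proves the claim.

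By Theorem \ref{thm:vk}, $f$ is homotopic to a PL embedding. The homotopy does not change the classes of $S_i$ and $T_i$.
\end{proof}

\subsection{Collapsing the bouquets}
For a vertex $v$ of $\Gamma$, let $X_v\subset\Gamma^+$ be the union of $\{v\}$ and the spheres $S_i,T_i$ with $v_i=v$. Let $\Lambda_v\subset H$ be the span of the corresponding classes $s_i,t_i$. By Lemma \ref{lem:lattice}(b),
\begin{equation}\label{eq:split}
H\otimes\Zh=\bigoplus_v\Lambda_v\otimes\Zh,
\end{equation}
and the intersection form is unimodular over $\Zh$ on each summand.

\begin{proof}[Proof of Theorem \ref{thm:universal}]
Embed $\Gamma^+$ in $M$ as in Proposition \ref{prop:embedding}. By Lemma \ref{lem:unsubdivide}, there are a triangulation of $M$, a subcomplex $L$ subdividing $\Gamma^+$, and a simplicial map $h:L\to\Gamma^+$ with two properties. It is homotopic to the identity of $|\Gamma^+|$, and $h^{-1}(Z)\to Z$ is a homology isomorphism for every subpolyhedron $Z$.

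Let $g:L\to\Gamma$ be the composite of $h$ with the retraction that sends $X_v$ to $v$. By Lemma \ref{lem:quotient}, after a further subdivision of $M$, the map $g$ extends to a simplicial surjection
\[q:M\to\Delta,\]
where $\Delta$ contains $\Gamma$ as a subcomplex. The fibers of $q$ over $|\Gamma|$ are those of $g$, and the other fibers are convex cells. Write $F_y=q^{-1}(y)$. We have:
\begin{enumerate}[(i)]
\item if $y$ is not a vertex of $\Gamma$, then $F_y$ is acyclic over $\Zz$;
\item if $v$ is a vertex of $\Gamma$, then $F_v$ has the homology of the bouquet $X_v$, and $H_m(F_v;\Zz)$ maps isomorphically onto $\Lambda_v\subset H_m(M;\Zz)$.
\end{enumerate}

We first compute the local homology of $\Delta$ at a point $y$. Subdivide so that $y$ is a vertex and $q$ is still simplicial. Let $U$ be the open star of $y$, and put $N=q^{-1}(U)$. Then $N$ deformation retracts onto $F_y$. By (i) and the Vietoris--Begle theorem, $N-F_y\to U-y$ is a homology isomorphism. By duality in the oriented manifold $N$,
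\[H_i(N,N-F_y)\cong H^{2m-i}(F_y).\]

In case (i), the exact sequence of the pair $(N,N-F_y)$ shows that $U-y$ has the integral homology of $S^{2m-1}$. In case (ii), take coefficients in $\Zh$. The groups $\w H_i(N)$ vanish for $i\neq m$, and the groups $H_i(N,N-F_y)$ vanish for $i\neq m,2m$. The map
\[H_m(F_y)\cong H_m(N)\longrightarrow H_m(N,N-F_y)\cong H^m(F_y)\]
is the adjoint of the intersection form on $\Lambda_y\otimes\Zh$, so it is an isomorphism. Hence $U-y$ has the $\Zh$-homology of $S^{2m-1}$.

Since $\dim\Delta\leqslant2m$, it follows that $\Delta$ is a $2m$-dimensional $\Zh$-homology manifold. Case (i) also shows that the link of every face with at least two vertices is an integral homology sphere.

It remains to compute the global homology. Let $\widehat M$ be obtained from $M$ by collapsing each $F_v$ to a separate point. The induced map $\widehat M\to|\Delta|$ has acyclic fibers, so it is a homology isomorphism. There is an exact sequence
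\[\cdots\to\bigoplus_v\w H_i(F_v)\to\w H_i(M)\to\w H_i(\widehat M)\to\bigoplus_v\w H_{i-1}(F_v)\to\cdots.\]
With coefficients in $\Zh$, the first map is an isomorphism for $i=m$, by (ii) and \eqref{eq:split}. Its source vanishes for $i\neq m$, and its target vanishes for $i\neq m,2m$. Therefore $\Delta$ has the $\Zh$-homology of $S^{2m}$.
\end{proof}

\begin{rem}
Theorem \ref{thm:universal} applies to the $m$-skeleton of any simplex. So for $m\geqslant3$, both the van Kampen--Flores theorem and the Gr\"unbaum--Kalai--Sarkaria inequality $f_m\leqslant(m+2)f_{m-1}$ for the face numbers fail for subcomplexes of rational homology $2m$-spheres.
\end{rem}

\section{Weak Lefschetz property and subdivisions of homology spheres}\label{sec:WLP}

Let $\Gamma_N^j$ be the join of $j+1$ copies of a set of $N$ points. It has dimension $j$.

\begin{lem}\label{lem:dense}
Let $\Delta$ be a $(d-1)$-dimensional complex containing $\Gamma_N^j$, where $N>(d+1)(j+1)^j$. Then for every field $\kk$, every l.s.o.p.\ $\Theta$ and every linear form $\ell$, the map
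\[\cdot\,\ell:(\kk[\Delta]/\Theta)_j\to(\kk[\Delta]/\Theta)_{j+1}\]
is not surjective.
\end{lem}
\begin{proof}
Put $\Gamma=\Gamma_N^j$. This complex has $N^{j+1}$ facets and $(j+1)N$ vertices. Hence $\dim\kk[\Gamma]_{j+1}\geqslant N^{j+1}$ and $\dim\kk[\Gamma]_j\leqslant(j+1)^jN^j$. The cokernel in question surjects onto $(\kk[\Gamma]/(\Theta,\ell))_{j+1}$. The ideal $(\Theta,\ell)$ is generated by $d+1$ linear forms, so the dimension of this space is at least
\[N^{j+1}-(d+1)(j+1)^jN^j>0.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $d=n+1$ and $j=\lfloor d/2\rfloor$, and fix $N>(d+1)(j+1)^j$. By Lemmas \ref{lem:middle} and \ref{lem:dense}, it suffices to find a $\Zh$-homology $n$-sphere containing $\Gamma_N^j$.

If $n=2m\geqslant6$, then $j=m$, and Theorem \ref{thm:universal} provides one.

If $n=2m+1\geqslant13$, then $j=m+1$ and $m-3\geqslant3$. By Theorem \ref{thm:universal}, there are $\Zh$-homology spheres $\Delta_1\supset\Gamma_N^3$ and $\Delta_2\supset\Gamma_N^{m-3}$ of dimensions $6$ and $2m-6$. Their join has dimension $2m+1$ and contains $\Gamma_N^3*\Gamma_N^{m-3}=\Gamma_N^{m+1}$.
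\end{proof}

\begin{rem}
The cokernel can be made arbitrarily large by increasing $N$. The failure can also occur well below the middle degree. The join of $k$ copies of a $\Zh$-homology $6$-sphere containing $\Gamma_N^3$ has $d=7k$ and contains $\Gamma_N^{4k-1}$. For large $N$, Lemma \ref{lem:dense} and Poincar\'e duality show that no linear form is injective on $A_{3k}$.
\end{rem}

Let $\mathcal D_i(\Delta)$ be obtained from a $(d-1)$-dimensional complex $\Delta$ by stellar subdivisions at all of its faces of dimension at least $d-i$, in order of decreasing dimension. Fan \cite[\S4]{Fan20} proved that $\mathcal D_{d/2}(\Delta)$ has the WLP over $\Qq$ whenever $\Delta$ is a rational homology sphere and $d$ is even. The index $d/2$ is optimal.

\begin{cor}\label{cor:subdivision}
For every even $d\geqslant14$, there is a rational homology $(d-1)$-sphere $\Delta$ such that $\mathcal D_i(\Delta)$ fails the WLP over $\Qq$ for all $i<d/2$.
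\end{cor}
\begin{proof}
Take $\Delta\supset\Gamma_N^{d/2}$ as in the proof of Theorem \ref{thm:main}. For $i<d/2$, only faces of dimension greater than $d/2$ are subdivided. So $\mathcal D_i(\Delta)$ still contains $\Gamma_N^{d/2}$, and Lemmas \ref{lem:middle} and \ref{lem:dense} apply.
\end{proof}

\section{PL spheres associated to manifolds with odd torsion}\label{sec:PL}

In this section we prove Theorem \ref{thm:PL}. Fix an odd prime $p$ and an integer $n$ with $n=6$ or $n\geqslant8$. Put $d=n+1$ and $j=\lceil n/2\rceil$, so that $2n\geqslant3(j+1)$.

We will move the $j$-skeleton of a manifold with $p$-torsion into a sphere. The idea of exploiting odd torsion that the van Kampen obstruction does not detect was used by Avramidi, Okun and Schreve \cite{AOS21} to disprove the $\Ff_p$-version of the Singer conjecture.

\subsection{Embedding a skeleton in a sphere}
\begin{lem}\label{lem:moore}
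There is a closed connected orientable PL $n$-manifold $M$ with the $\Ff_2$-homology of $S^n$ and with $H_j(M;\Ff_p)\neq0$.
\end{lem}
\begin{proof}
Let $i=n-j=\lfloor n/2\rfloor$, and let $X$ be a simplicial complex homotopy equivalent to $S^{i-1}$ with an $i$-cell attached by a map of degree $p$, with $\dim X=i$. Embed $X$ in $\Rr^{n+1}$ by general position. Let $U$ be a regular neighborhood of $X$ and put $M=\partial U$.

Since $U$ is $\Ff_2$-acyclic, Lefschetz duality shows that $M$ has the $\Ff_2$-homology of $S^n$. With coefficients in $\Ff_p$ we have $H_i(U,M)\cong H^{n+1-i}(X)=0$. So $H_i(M)$ surjects onto $H_i(U)\cong\Ff_p$. By Poincar\'e duality, $H_j(M;\Ff_p)\neq0$.
\end{proof}

Fix a PL triangulation of $M$, and let $\Gamma$ be its $j$-skeleton.

\begin{prop}\label{prop:skeleton}
The complex $\Gamma$ is a subcomplex of a PL $n$-sphere.
\end{prop}
\begin{proof}
Let $W\supset\Gamma$ be obtained from $M$ by deleting the interior of one facet. It is an $\Ff_2$-acyclic manifold with boundary. Its deleted product $\w W$ is homotopy equivalent to the complement of the diagonal in $W^\circ\times W^\circ$, where $W^\circ$ is the interior of $W$. By the Thom isomorphism for the diagonal, $\w W$ has the $\Ff_2$-homology of $S^{n-1}$.

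Let $Y$ be the quotient of $\w W$ by its involution, and let $\eta$ be the associated real line bundle on $Y$. In the Gysin sequence
\[H^i(\w W;\Ff_2)\to H^i(Y;\Ff_2)\xrightarrow{\ w_1(\eta)\ }H^{i+1}(Y;\Ff_2),\]
the second map is injective for $i\geqslant n$. Since $Y$ is a finite complex,
\begin{equation}\label{eq:vanish}
H^i(Y;\Ff_2)=0\quad\text{for all }i\geqslant n.
\end{equation}

Equivariant maps to $S^{n-1}$ correspond to sections of the sphere bundle of $\eta^{\oplus n}$. The first obstruction to such a section is the Euler class $e(\eta)^n\in H^n(Y;\Zz')$, where $\Zz'$ is the orientation system of $\eta^{\oplus n}$. This class is killed by $2$, because $2e(\eta)=0$. By \eqref{eq:vanish}, multiplication by $2$ is surjective on the finitely generated group $H^n(Y;\Zz')$. So this group is finite of odd order, and the obstruction vanishes. The next obstruction lies in $H^{n+1}(Y;\pi_n(S^{n-1}))=H^{n+1}(Y;\Ff_2)=0$. Thus there is a section over the $(n+1)$-skeleton of $Y$.

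Since $\dim\w\Gamma\leqslant2j\leqslant n+1$, we obtain an equivariant map $\w\Gamma\to S^{n-1}$. Now apply Theorems \ref{thm:weber} and \ref{thm:fary}.
\end{proof}

\subsection{The face ring of the skeleton}
Let $\kk$ be an infinite field of characteristic $p$. Put $s=2j+2-d$, so that $s=1$ for even $n$ and $s=2$ for odd $n$.

\begin{lem}\label{lem:socle}
For all linear forms $\theta_1,\dots,\theta_d,\ell$ in $\kk[\Gamma]$,
\[\big(\kk[\Gamma]/(\theta_1,\dots,\theta_d,\ell^s)\big)_{j+1}\neq0.\]
\end{lem}
\begin{proof}
The choices for which this space vanishes form a Zariski open set. So we may assume that $\Theta=(\theta_1,\dots,\theta_d)$ is an l.s.o.p.\ for $\kk[M]$. The rings $\kk[\Gamma]$ and $\kk[M]$ agree in degrees at most $j+1$. Hence the space in question is the cokernel of
\[\cdot\,\ell^s:A_{d-j-1}\to A_{j+1},\qquad A=\kk[M]/\Theta.\]
This map kills the socle. With $I$ as in Theorem \ref{thm:NS}, its rank is therefore at most
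\begin{align*}
\dim(A/I)_{d-j-1}&=\dim(A/I)_{j+1}\\
&=\dim A_{j+1}-\binom d{j+1}\dim H_j(M;\kk).
\end{align*}
By Lemma \ref{lem:moore}, this is less than $\dim A_{j+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:PL}]
Let $\Delta\supset\Gamma$ be the PL sphere of Proposition \ref{prop:skeleton}. The restriction $\kk[\Delta]\to\kk[\Gamma]$ is surjective. By Lemma \ref{lem:socle}, the map
\[\cdot\,\ell^s:(\kk[\Delta]/\Theta)_{d-j-1}\to(\kk[\Delta]/\Theta)_{j+1}\]
is not surjective for any $\Theta$ and $\ell$. So the Lefschetz property fails. If $n$ is even, then $s=1$ and $j=\lfloor d/2\rfloor$, and the WLP fails by Lemma \ref{lem:middle}.
\end{proof}

\section{Anisotropy and spheres with few singularities}\label{sec:anisotropy}

Let $\Delta$ be a $\kk$-homology $(d-1)$-sphere, where $\kk$ is now any field. Take indeterminates $a_{kv}$ and $z_v$, where $1\leqslant k\leqslant d$ and $v$ runs over the vertices, and put
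\[K_0=\kk(a_{kv}),\qquad K=K_0(z_v),\qquad\theta_k=\sum_va_{kv}x_v,\qquad\ell=\sum_vz_vx_v.\]
Let $A^0=K_0[\Delta]/\Theta$ and $A=K\otimes_{K_0}A^0$. Following \cite{PP20}, we call $\Delta$ \emph{generically anisotropic over $\kk$} if $u^2\neq0$ for every nonzero $u\in A^0_i$ with $i\leqslant d/2$.

\subsection{Isotropic elements}
The next lemma is an infinitesimal form of the perturbation argument of \cite{A18}.

\begin{lem}\label{lem:derivative}
If $u\in A_i$ and $\ell^su=0$ with $s\geqslant1$, then $s\,x_v\ell^{s-1}u^2=0$ for every vertex $v$. In particular, if $\ell u=0$ and $2i<d$, then $u^2=0$.
\end{lem}
\begin{proof}
The operator $\partial_v=\partial/\partial z_v$ acts on $K\otimes_{K_0}A^0$ as a derivation, and $\partial_v\ell=x_v$. Differentiating $\ell^su=0$ gives $s\,x_v\ell^{s-1}u+\ell^s\partial_vu=0$. Multiplying by $u$ gives the first claim. For $s=1$ it says that $u^2$ lies in the socle of $A$, which is $A_d$.
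\end{proof}

\begin{cor}\label{cor:isotropic}
Let $m\geqslant3$. For every field $\kk$ of odd characteristic, some PL $2m$-sphere is not generically anisotropic over $\kk$. Some rational homology $2m$-sphere is not generically anisotropic over any field of characteristic zero.
\end{cor}
\begin{proof}
Take the sphere of Theorem \ref{thm:PL} or Theorem \ref{thm:main}, respectively. The map $\cdot\,\ell:A_m\to A_{m+1}$ is a non-surjective map between spaces of equal dimension, so it kills some $u\neq0$. By Lemma \ref{lem:derivative}, $u^2=0$. After clearing denominators, $u$ is a polynomial in the $z_v$ with coefficients in $A^0_m$. Its leading coefficient in any monomial order is nonzero and has square zero.
\end{proof}

\subsection{Passing from links to the whole sphere}
From now on $\kk=\Qq$.

\begin{lem}\label{lem:link}
Let $\rho$ be a face whose link is an $\Ff_2$-homology sphere, and put $e=d-|\rho|$. If $u\in A_i$, $2i\leqslant e$ and $\xx_\rho\ell^{e-2i}u^2=0$, then $\xx_\rho u=0$.
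\end{lem}
\begin{proof}
Put $A_\rho=K[\st_\rho\Delta]/\Theta$. Use $\theta_1,\dots,\theta_{|\rho|}$ to eliminate the variables $x_v$ with $v\in\rho$. This identifies $A_\rho$ with the quotient of $K[\lk_\rho\Delta]$ by $e$ linear forms $\sum_wa'_{kw}x_w$, and it takes $\ell$ to a form $\sum_wz'_wx_w$.

The differences $a'_{kw}-a_{kw}$ and $z'_w-z_w$ involve only the indeterminates $a_{k'w'}$ with $k'\leqslant|\rho|$, and the indeterminates attached to vertices of $\rho$. So the $a'_{kw}$ and $z'_w$ are part of a transcendence basis that generates $K$ over $\Qq$. After the substitution $x_w\mapsto x_w/z'_w$, we are in the situation of Theorem \ref{thm:KX}, up to a purely transcendental extension of the field. Such an extension preserves anisotropy, by the leading coefficient argument used above. Hence the quadratic form $u\mapsto\ell^{e-2i}u^2$ is anisotropic on $(A_\rho)_i$.

Multiplication by $\xx_\rho$ defines a map of $A$-modules $A_\rho\to A$. It takes the monomial of a facet of the link, which spans the socle of $A_\rho$, to the monomial of a facet of $\Delta$. So it is injective. The hypothesis therefore says that $\ell^{e-2i}u^2=0$ in $A_\rho$. By anisotropy, $u=0$ in $A_\rho$, that is, $\xx_\rho u=0$.
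\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:positive}]
(a) Let $2i<d$, and suppose that $u\in A_i$ satisfies $\ell^{d-2i}u=0$. By Lemma \ref{lem:derivative}, $x_v\ell^{d-1-2i}u^2=0$ for every vertex $v$. By Lemma \ref{lem:link}, $x_vu=0$ for every $v$. Thus $u$ lies in the socle, and $u=0$. Since $\dim A_i=\dim A_{d-i}$, the pair $(\Theta,\ell)$ has the Lefschetz property over $K$. This is a Zariski open condition on the coefficients, so it also holds for some rational values of $a_{kv}$ and $z_v$.

(b) Let $i\leqslant\lfloor d/2\rfloor-1$, so that $2i\leqslant d-r$. Suppose that $u\in A_i$ satisfies $\ell u=0$. Then $u^2=0$ by Lemma \ref{lem:derivative}. By Lemma \ref{lem:link}, $\xx_\rho u=0$ for every face $\rho$ with $r$ vertices. These monomials span $A_r$, and $i+r\leqslant d$, so $u=0$ by Poincar\'e duality. Hence $\dim(A/(\ell))_i=g_i$ for all $i\leqslant\lfloor d/2\rfloor$, and the $g$-vector is an $M$-vector.
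\end{proof}

\appendix
\section{Two facts about triangulations}\label{appdx}

\subsection{Undoing a subdivision}
\begin{lem}\label{lem:unsubdivide}
Let a complex $K$ be PL embedded in a closed PL manifold $M$. Then some triangulation of $M$ contains a subdivision $L$ of $K$ as a subcomplex, and there is a simplicial map $h:L\to K$ such that:
\begin{enumerate}[(a)]
\item $h$ is homotopic to the identity of $|K|$;
\item for every subpolyhedron $Z\subset|K|$, the map $h^{-1}(Z)\to Z$ is an isomorphism on integral homology.
\end{enumerate}
\end{lem}
\begin{proof}
Some subdivision of $K$ is a subcomplex of a triangulation of $M$. It has a further subdivision $L$ that is an iterated derived subdivision of $K$, and $L$ extends to a subdivision of $M$ \cite[Chapter 1]{Ze63}. In particular, $L$ is obtained from $K$ by a sequence of stellar subdivisions. Properties (a) and (b) are preserved under composition, so it suffices to construct $h$ for a single stellar subdivision.

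Suppose that the face $\sigma$ is subdivided, with new vertex $w$. Choose $u\in\sigma$, and let $h$ send $w$ to $u$ and fix all other vertices. This map is simplicial, and the straight-line homotopy gives (a).

Let $y$ be an interior point of a face $\tau$ of $K$. If $u\notin\tau$, then only $\tau$ maps onto $\tau$. If $u\in\tau$, then only $\tau$, $\tau\cup\{w\}$ and $(\tau\setminus\{u\})\cup\{w\}$ can map onto $\tau$. Either all three are faces of the subdivision, or exactly one of $\tau$ and $(\tau\setminus\{u\})\cup\{w\}$ is. So $h^{-1}(y)$ is a segment or a point, and (b) follows from the Vietoris--Begle theorem.
\end{proof}

\subsection{Extending a simplicial map}
The subdivision used below is the biased derived subdivision of \cite{AP24}.

\begin{lem}\label{lem:quotient}
Let $L$ be a subcomplex of a complex $M$, and let $g:L\to\Gamma$ be a simplicial surjection. Then there are a subdivision $M'\supset L$ of $M$, a complex $\Delta\supset\Gamma$ and a simplicial surjection $q:M'\to\Delta$ extending $g$, such that $q^{-1}(|\Gamma|)=|L|$ and $q^{-1}(y)$ is a convex cell for every $y\notin|\Gamma|$.
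\end{lem}
\begin{proof}
Subdivide stellarly at all faces outside $L$, in order of decreasing dimension. In the resulting complex $M_1$, the subcomplex $L$ is full. Repeat the operation on $M_1$ to obtain $M'$. The faces of $M'$ are the sets $\sigma\cup\mathbf b$, where $\sigma\in L$ and $\mathbf b$ is the set of barycenters of a possibly empty chain $\rho_1\subsetneq\dots\subsetneq\rho_k$ of faces of $M_1$ outside $L$, with $\sigma\subset\rho_1$ if $k\geqslant1$.

Let $\Delta$ consist of the sets $g(\sigma)\cup\mathbf b$, and let $q$ be $g$ on $L$ and the identity on the other vertices. Then $\Gamma\subset\Delta$ and $q^{-1}(|\Gamma|)=|L|$.

Suppose that $y$ is an interior point of a face $g(\sigma)\cup\mathbf b$ with $\mathbf b\neq\varnothing$. Since $L$ is full in $M_1$, the vertices of $\rho_1$ that lie in $L$ form a face $\sigma_1$ of $L$. Every face of $M'$ whose image is $g(\sigma)\cup\mathbf b$ is contained in $\sigma_1\cup\mathbf b$. Hence $q^{-1}(y)$ is a fiber of an affine map on a single simplex, and so it is a convex cell.
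\end{proof}

\end{document}
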